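\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{proper}[theo]{Property}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}

\title{Thresholds and local configurations in ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Kahn--Kalai conjecture is proved for binary random fields satisfying the FKG lattice condition, with no assumption on the range or the strength of the interaction. In particular, for the ferromagnetic Ising model on any graph with $N$ vertices and at any temperature, the threshold magnetic field of every monotone property is determined by expected numbers of patterns, up to an additive error $\frac12\log\log N+O(1)$. Talagrand's conjecture on selector processes and Janson's inequality are established in the same generality. Finally, it is shown that a coarse threshold is always accompanied by configurations of bounded size whose presence almost decides the property.
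\end{abstract}

\section{Introduction}

Since the work of Erd\H{o}s and R\'enyi \cite{ER}, thresholds in random graphs have been explained by counting witnesses: a property is unlikely as long as the expected number of subgraphs that certify it is small. Several general theorems show how much this simple count captures. Kahn and Kalai \cite{KK} conjectured that it locates the threshold of \emph{every} increasing property up to a logarithmic factor. Park and Pham \cite{PP1} proved this, following \cite{ALWZ,FKNP}, and also proved Talagrand's related conjecture on selector processes \cite{Tal,PP2}. Janson's inequality \cite{JLR,Jan} turns the count into an exponential bound for the probability that no witness occurs. The theorems of Friedgut, Bourgain and Hatami \cite{Fri,Hat} say that only small witnesses can make a threshold coarse. All these results rest on the independence of the edges.

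Coupier \cite{Cou08,Cou10}, after Coupier, Doukhan and Ycart \cite{CDY}, developed the first steps of such a theory for the Ising model on a lattice torus. Subgraphs are replaced with local configurations, and their probabilities with explicit weights. When the magnetic field dominates the pair potential, the weight of a fixed configuration gives its threshold of appearance and exponential bounds for its absence. Multiplied by a logarithm, it also gives a condition for the configuration to occur everywhere \cite{Cou10}. We ask whether such counts govern all increasing properties, whatever the graph and the interaction.

Let $V$ be the vertex set of a finite graph and let $b_{xy}\ge0$ be pair potentials on its edges. The Ising measure with magnetic field $a$ is
\begin{equation}\label{ising}
\mu_{a,b}(\sigma)=\frac1{Z_{a,b}}\exp\Big(a\sum_{x}\sigma(x)+\sum_{\{x,y\}}b_{xy}\,\sigma(x)\sigma(y)\Big),\qquad \sigma\in\{-1,+1\}^V .
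\end{equation}
Let $F$ be a nontrivial increasing event, and let $a_c$ be the field at which it has probability $1/2$. Suppose that every configuration of $F$ is positive on some member of a family $\cG$ of vertex sets. If the expected number of entirely positive members of $\cG$ is at most $1/2$, then $a\le a_c$. Let $a_E$ be the best lower bound on $a_c$ obtained in this way.

Our main result is that this bound is always nearly exact. If $a_c\le 0$ and the minimal configurations of $F$ have at most $\ell$ positive vertices, then
\begin{equation}\label{intro}
a_E\;\le\;a_c\;\le\;a_E+\tfrac12\log\big(60\log(4\ell)\big).
\end{equation}
The case $a_c\ge0$ follows by exchanging the two spins. The error depends neither on the graph nor on the potentials, and its term $\frac12\log\log\ell$ cannot be reduced. Inequality \eqref{intro} is a special case of Theorem \ref{main}, which holds for all measures satisfying the FKG lattice condition. For product measures it is the Park--Pham theorem, and without the lattice condition it is false. Theorem \ref{selector} removes the dependence on $\ell$ when only half of a witness is required. This is Talagrand's selector conjecture for the same class of measures.

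The Park--Pham theorem has been refined in several directions: optimal error probability \cite{Bell}, densities close to one \cite{PR}, and unequal densities \cite{PV,DG}. Dependent models have been reached by coupling them with a product measure, as in \cite{DG}. Such a comparison cannot give \eqref{intro}, because it ignores the correlations that make a witness cheap (Section \ref{motivation}). We know of no earlier expectation threshold theorem for interacting systems of this generality.

Our second goal is to bound the probability that no member of a given family occurs. Theorem \ref{janson} extends Janson's inequality to all FKG measures. Although any two witnesses may be strongly correlated, only intersecting pairs enter the bound. On the torus it gives estimates of the type of \cite[Theorem 4.1]{Cou10} for all values of the potentials.

Our third goal is to understand coarse thresholds. The influence theorem of Graham and Grimmett \cite{GG} gives sharp thresholds for symmetric events under FKG measures, but it carries no information when positive vertices are very rare. The results of \cite{KLMM} require a mixing condition. Theorem \ref{booster} requires no symmetry, no mixing and no lower bound on the density. It says that if the threshold of $F$ is coarse, then with probability bounded away from zero the configuration contains a bounded set whose presence makes $F$ almost certain. This extends the criteria of Bourgain and Hatami. Its proof uses the recent solution of Friedgut's conjecture for product measures \cite{LM,FM}.

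Apart from this last theorem, everything comes from one observation. Erase each positive vertex independently, with a given probability. The \emph{point probabilities} of the thinned configuration are then, up to explicit factors, the \emph{correlation functions} of the original model in a lower field (Lemma \ref{thinning}). Thinning is familiar from the study of mixing times, where it underlies the field dynamics \cite{CFYZ} and the negative-fields localization \cite{CE}. Combined with the FKG inequality, it provides a substitute for independence which is strong enough for the counting arguments of \cite{PP1,BMM,Jan}.

Section \ref{sec:def} introduces ferromagnetic measures, covers and thresholds. The tools are gathered in Section \ref{sec:tools}. Section \ref{sec:janson} contains the exponential bounds. Expectation thresholds are the subject of Section \ref{sec:KK}: the difficulty is explained in Section \ref{motivation}, and the results are stated in Section \ref{results} and proved in Section \ref{proofs}. Coarse thresholds are treated in Section \ref{sec:coarse}.

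\section{Configurations and covers}\label{sec:def}

Let $V$ be a finite set. A configuration is identified with its set $X\subset V$ of positive vertices. A probability measure $\mu$ on configurations is called \emph{ferromagnetic} if it gives positive mass to each of them and satisfies the FKG lattice condition
\[
\mu(X\cup X')\,\mu(X\cap X')\ge\mu(X)\,\mu(X')\qquad\text{for all }X,X'\subset V .
\]
For $\lambda>0$, let $\mu_\lambda$ be the probability measure proportional to $\lambda^{|X|}\mu(X)$. It is ferromagnetic too. Its \emph{correlation function} is
\[
\rho_\lambda(S)=\mu_\lambda(S\subset X),\qquad S\subset V .
\]
We write $\rho_\lambda(x)$ for $\rho_\lambda(\{x\})$, and $\lambda_*$ for the largest $\lambda$ such that $\rho_\lambda(x)\le1/2$ for all $x$.

The Ising measure \eqref{ising} is $\mu_\lambda$ for $\mu=\mu_{0,b}$ and $\lambda=e^{2a}$. By symmetry, $\lambda_*=1$. Another example is the random-cluster measure with any $q\ge1$ on any finite graph. There $V$ is the edge set, $\lambda=p/(1-p)$ and $\lambda_*\ge1$; see \cite{Gri}.

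An event $F$ is \emph{increasing} if it is closed under taking supersets, and \emph{nontrivial} if $\varnothing\notin F$ and $V\in F$. We denote by $\ell=\ell(F)$ the largest size of a minimal element of $F$. By the FKG inequality,
\begin{equation}\label{russo}
\lambda\frac{d}{d\lambda}\mu_\lambda(F)=\Cov_{\mu_\lambda}(\one_F,|X|)\ge0 .
\end{equation}
For nontrivial increasing $F$, the rational function $\mu_\lambda(F)$ thus increases strictly from $0$ to $1$. The \emph{threshold} $\lambda_c=\lambda_c(F)$ is the point where it equals $1/2$.

A family $\cG$ of subsets of $V$ \emph{covers} $F$ if each element of $F$ contains a member of $\cG$. The \emph{expectation threshold} of $F$ is
\[
\lambda_E=\lambda_E(F)=\sup\Big\{\lambda:\ \sum_{S\in\cG}\rho_\lambda(S)\le\tfrac12\text{ for some cover }\cG\text{ of }F\Big\}.
\]
It is positive, and the union bound gives $\lambda_E\le\lambda_c$. For the Ising model, $\lambda_c=e^{2a_c}$ and $\lambda_E=e^{2a_E}$.

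When we refer to \emph{the torus}, we mean the setting of \cite{Cou10}: a translation invariant graph on $(\mathbb Z/n\mathbb Z)^d$, of degree $\cV$, with a constant pair potential $b\ge0$. The \emph{weight} of $S$ is then
\[
W(S)=\frac{\mu_{a,b}(X=S)}{\mu_{a,b}(X=\varnothing)}=\exp\big(2a|S|-2b\gamma(S)\big),
\]
where $\gamma(S)$ is the number of edges leaving $S$.

\section{The main tools}\label{sec:tools}

We use three tools: monotonicity, a lower bound on the growth of correlation functions, and thinning. The first is classical; see \cite{FKG} and \cite[Chapter 2]{Gri}.

\begin{proper}\label{mono}
Let $\mu$ be ferromagnetic. Multiply $\mu(X)$ by $\prod_{x\in X}u_x$, where $u_x>0$, normalize, and condition on the states of some vertices. Under the resulting measure, any two increasing functions are nonnegatively correlated. This measure is stochastically increasing in each $u_x$ and in the prescribed states. Conditioning a further vertex to be positive increases it, and conditioning it to be negative decreases it.
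\end{proper}

In particular $\rho_\lambda(S)$ is nondecreasing in $\lambda$, and
\begin{equation}\label{super}
\rho_\lambda(S\cup T)\ge\rho_\lambda(S)\,\rho_\lambda(T).
\end{equation}

On the torus, correlation functions and weights are comparable when the field is dominant:
\begin{equation}\label{weights}
2^{-|S|}W(S)\le\rho_\lambda(S)\le2^{\cV|S|}W(S)\qquad\text{if }a+\cV b\le0 .
\end{equation}
For the lower bound, which only needs $a\le0$, condition all vertices outside $S$ to be negative. This gives $\rho_\lambda(S)\ge W(S)/\sum_{T\subset S}W(T)$, and each $W(T)$ is at most $1$. For the upper bound, note that deleting a positive vertex does not decrease the weight. Delete from $X\supset S$ the neighbors of $S$ that are not in $S$. This map is at most $2^{\cV|S|}$-to-one, and its image has weight $W(S)W(T)$, where $T$ is what remains outside $S$. Summing over $T$ gives \eqref{weights}.

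The second tool says that, below $\lambda_*$, correlation functions grow at least as fast as those of a product measure.

\begin{lemm}\label{growth}
If $\lambda\le\lambda_*$ and $0<s\le u\le1$, then for all $S\subset V$,
\[
\rho_{u\lambda}(S)\ge\Big(\frac{u}{2s}\Big)^{|S|}\rho_{s\lambda}(S).
\]
\end{lemm}

\begin{proof}
By \eqref{russo} and Property \ref{mono},
\begin{equation}\label{logder}
v\frac{d}{dv}\log\rho_{v\lambda}(S)=\sum_{x\in V}\big(\mu_{v\lambda}(x\in X\mid S\subset X)-\rho_{v\lambda}(x)\big)\ge\sum_{x\in S}\big(1-\rho_{v\lambda}(x)\big).
\end{equation}
For $S=\{x\}$, this says that the odds $o(v)=\rho_{v\lambda}(x)/(1-\rho_{v\lambda}(x))$ satisfy $v\,o'(v)\ge o(v)$. Since $o(1)\le1$, we get $o(v)\le v$ for $v\le1$, that is, $1-\rho_{v\lambda}(x)\ge1/(1+v)$. Insert this in \eqref{logder} and use
\[
\int_s^u\frac{dv}{v(1+v)}=\log\frac{u(1+s)}{s(1+u)}\ge\log\frac u{2s}.\qedhere
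\]
\end{proof}

We come to thinning. Let $X$ have law $\mu_\lambda$, and let $(\theta_x)_{x\in V}$ be independent uniform marks in $[0,1]$, independent of $X$. Put
\[
Y_t=\{x\in X:\ \theta_x\le t\}.
\]
The sets $Y_t$ increase from $\varnothing$ to $X$. For $0<t\le 1$ and $S\subset V$, define
\[
c_t(S)=\PP(S\subset Y_t\mid Y_t\setminus S=\varnothing).
\]

\begin{lemm}\label{thinning}
\emph{(i)} Let $\Delta>0$ and $j\ge1$ be such that $u=1-j\Delta>0$. For any sets $Z_1\subset\dots\subset Z_j$,
\begin{equation}\label{identity}
\PP(Y_\Delta=Z_1,\dots,Y_{j\Delta}=Z_j)=\EE\big[u^{|X|}\big]\Big(\frac\Delta u\Big)^{|Z_j|}\rho_{u\lambda}(Z_j).
\end{equation}
Consequently, the conditional law $P$ of $Y_{j\Delta}$ given $Y_\Delta,\dots,Y_{(j-1)\Delta}$ satisfies, for all disjoint $Z$ and $T$,
\begin{equation}\label{ratio}
P(Z\cup T)\ge\Big(\frac\Delta u\Big)^{|T|}\rho_{u\lambda}(T)\,P(Z).
\end{equation}
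\emph{(ii)} For $0<t\le1$, we have $\PP(S\subset Y_t\mid Y_t\setminus S)\ge c_t(S)$. If $t<1$, then moreover $c_t(S)\ge t^{|S|}\rho_{(1-t)\lambda}(S)$.
\end{lemm}

\begin{proof}
The event in \eqref{identity} occurs if and only if $X$ contains $Z_j$, each vertex of $Z_j$ has its mark in a prescribed interval of length $\Delta$, and the other vertices of $X$ have marks larger than $j\Delta$. Its probability is therefore
\[
\Delta^{|Z_j|}\sum_{X\supset Z_j}\mu_\lambda(X)\,u^{|X|-|Z_j|},
\]
which is the right-hand side of \eqref{identity}. If $P(Z)>0$, apply \eqref{identity} with $Z_j=Z\cup T$ and with $Z_j=Z$, divide, and use \eqref{super}. This gives \eqref{ratio}.

For (ii), condition on $Y_t\setminus S=Z$. The law of $X$ becomes proportional to
\[
\mu_\lambda(X)\,(1-t)^{|X\setminus(S\cup Z)|}\,\one\{Z\subset X\},
\]
with the convention $0^0=1$, and the marks in $S$ remain uniform and independent of $X$. By Property \ref{mono}, this law is stochastically smallest for $Z=\varnothing$, and it then dominates $\mu_{(1-t)\lambda}$.
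\end{proof}

The inequality \eqref{ratio} holds whatever the past of the process, and it involves the true probability of seeing $T$ at a lower field. These are the two features needed in Section \ref{sec:KK}.

\section{Exponential bounds for the absence of a family}\label{sec:janson}

Let $\cH$ be a nonempty finite family of nonempty subsets of $V$, repetitions being allowed. Let $N(X)$ be the number of its members contained in $X$. Fix $\lambda>0$ and $0<t\le1$, and set
\[
d(S)=\sum_{S'\in\cH:\ S'\cap S\ne\varnothing}t^{|S'\setminus S|}\,\mu_\lambda(S'\subset X\mid S\subset X),
\]
\[
M=\sum_{S\in\cH}c_t(S),\qquad D=\sum_{S\in\cH}c_t(S)\,d(S).
\]

\begin{theo}\label{janson}
For every ferromagnetic measure and every $0\le v\le1$,
\[
\mu_\lambda(N=0)\le\exp\Big(-\frac{M^2}{D}\Big),\qquad
\mu_\lambda\big(N\le(1-v)M\big)\le\exp\Big(-\frac{v^2M^2}{2D}\Big).
\]
\end{theo}

For a product measure and $t=1$, $M$ is the mean of $N$, and these are Janson's inequalities \cite{Jan}. In general, the correlations between disjoint members of $\cH$ do not appear in $D$. They are paid for in $c_t$, which by Lemma \ref{thinning} is controlled by the correlation function at a lower field.

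\begin{coro}\label{torus}
On the torus, let $S$ have $k\ge1$ vertices and let $\Lambda$ be any set of vertices. Let $Q$ be the probability that none of the translates $x+S$, $x\in\Lambda$, is entirely positive. For all $a\in\mathbb R$, $b\ge0$ and $0<t<1$, with $\lambda=e^{2a}$,
\[
\big(1-\rho_\lambda(S)\big)^{|\Lambda|}\le Q\le\exp\big(-k^{-2}t^k\,|\Lambda|\,\rho_{(1-t)\lambda}(S)\big).
\]
If $a\le0$, then also $Q\le\exp(-k^{-2}2^{-k}|\Lambda|\,W(S))$.
\end{coro}

The lower bound is the FKG inequality. The upper bounds follow from Theorem \ref{janson}, since $d(\cdot)\le k^2$ and $c_1(S)=W(S)/\sum_{T\subset S}W(T)$. When the field is dominant and $W(S)$ is small, \eqref{weights} shows that $-\log Q$ is of order $|\Lambda|W(S)$, as in \cite{Cou10}. The corollary remains valid in weak fields and at the critical point.

\begin{proof}[Proof of Theorem \ref{janson}]
We apply the Laplace transform argument of \cite{Jan} to $Y=Y_t$. Since $N(Y)\le N(X)$, it is enough to bound the lower tail of $N(Y)$. For $z\ge0$, let $\psi(z)=\EE e^{-zN(Y)}$, so that
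\[
-\psi'(z)=\sum_{S\in\cH}\EE\big[\one\{S\subset Y\}\,e^{-zN(Y)}\big].
\]
Write $N(Y)=N_S+N_S'$, where $N_S$ counts the members that meet $S$. Given $S\subset Y$, the set $X$ has law $\mu_\lambda(\cdot\mid S\subset X)$ and the marks outside $S$ are still independent. Both $e^{-zN_S}$ and $e^{-zN'_S}$ are decreasing in $X$ and increasing in these marks. Applying Property \ref{mono} for fixed marks, and then Harris' inequality to the marks, shows that they are nonnegatively correlated. Hence
\[
\EE\big[\one\{S\subset Y\}e^{-zN(Y)}\big]\ge\EE\big[e^{-zN_S}\mid S\subset Y\big]\;\EE\big[\one\{S\subset Y\}e^{-zN'_S}\big].
\]
The first factor is at least $e^{-zd(S)}$, by Jensen's inequality. Since $N'_S$ is a function of $Y\setminus S$, Lemma \ref{thinning}(ii) bounds the second factor from below by $c_t(S)\EE e^{-zN'_S}\ge c_t(S)\psi(z)$. Using Jensen's inequality again,
\[
-(\log\psi)'(z)\ge\sum_{S\in\cH}c_t(S)e^{-zd(S)}\ge Me^{-zD/M},
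\]
and therefore
\[
\log\psi(z)\le-\frac{M^2}{D}\big(1-e^{-zD/M}\big).
\]
Letting $z\to\infty$ gives the first bound. The second follows from Markov's inequality with $z=vM/D$ and from $1-e^{-v}\ge v-v^2/2$.
\end{proof}

\section{Thresholds and expectation thresholds}\label{sec:KK}

\subsection{Motivation}\label{motivation}

Two simpler substitutes for $\rho_\lambda$ come to mind: the weights, and the products of one-vertex densities. Both fail. Consider the Ising model on $m$ disjoint edges, and let $b\to\infty$. In the limit, each edge is entirely positive with probability $\lambda^2/(1+\lambda^2)$, and entirely negative otherwise. The events
\[
F_1=\{X\ne\varnothing\},\qquad F_2=\{\text{some edge is entirely positive}\}
\]
both have a threshold of order $m^{-1/2}$. The singletons cover $F_1$, and their total weight $2m\lambda e^{-2b}$ tends to $0$ for every $\lambda$. So weights do not even give a valid first moment bound. On the other hand, the product measure with the same densities reaches $F_2$ only when $\lambda$ is of order $m^{-1/4}$. A comparison with independent spins thus loses a power of $m$, although $\ell(F_2)=2$.

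The proof of Park and Pham uses independence twice. It writes the random set as a union of independent samples, and it compares the probabilities of the configurations $Z$ and $Z\cup T$. For $\mu_\lambda$ there is no such decomposition, and the direct comparison only produces the weight of $T$. The process $(Y_t)$ resolves both difficulties.

\subsection{The main results}\label{results}

In this section, $\mu$ is any ferromagnetic measure and $F$ is any nontrivial increasing event.

\begin{theo}\label{main}
For every $\lambda\le\lambda_*$,
\[
\mu_\lambda(F)\ge1-2\ell\exp\Big(-\frac{\lambda}{60\,\lambda_E}\Big).
\]
In particular,
\[
\min(\lambda_c,\lambda_*)\le60\,\lambda_E\log(4\ell).
\]
\end{theo}

For the Ising model $\lambda_*=1$, and this is \eqref{intro}. If $a_c>0$, the theorem applies to the increasing event
\[
F^\dagger=\{X:\ V\setminus X\notin F\},
\]
whose threshold field is $-a_c$. So the threshold of every increasing event is located, within $\frac12\log(60\log(4|V|))$, by counting patterns of the minority spin. In the regime of \eqref{weights}, the correlation functions may be replaced with weights, at the price of a further shift of the field depending only on $\cV$.

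The theorem is usually applied through the following remark. Let $A$ be \emph{any} random subset of $V$ such that
\begin{equation}\label{spread}
\PP(A\in F)>\tfrac12\qquad\text{and}\qquad\PP(S\subset A)\le\rho_{\lambda_0}(S)\quad\text{for all }S .
\end{equation}
The union bound shows that $\lambda_E\le\lambda_0$. Thus an inequality between correlation functions transfers every likely increasing property from $A$ to the ferromagnet, after a logarithmic increase of $\lambda$ within $(0,\lambda_*]$.

None of the features of Theorem \ref{main} can be removed. Let $\mu$ be uniform, so that the spins are independent. Divide $V$ into $\ell$ blocks of $m\ge2$ vertices, and let $F$ be the event that each block contains a positive vertex. This is the simplest instance of ubiquity in the sense of \cite{Cou10}. Choosing one uniform vertex in each block and using \eqref{spread}, we get $\lambda_E\le1/(m-1)$. On the other hand,
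\[
(1+\lambda_c)^m=(1-2^{-1/\ell})^{-1}\in[\ell,2\ell].
\]
For large $m$ we have $\lambda_c\le\lambda_*$ and $\lambda_c/\lambda_E\ge(1-1/m)\log\ell$, so the logarithm is needed. For $m=2$ we have $\lambda_c/\lambda_E\ge\sqrt\ell-1$, so the restriction to $\lambda\le\lambda_*$ is needed.

To see the role of the lattice condition, divide $V$ into four blocks of three vertices. Let $X$ be a uniformly chosen block, and let $F$ be the event that $X$ meets the first block. Then $\mu_\lambda$ does not depend on $\lambda$, all densities equal $1/4$, $\ell=1$, and every cover has expected count at least $3/4$. Yet $\mu_\lambda(F)=1/4$. A small perturbation makes $\mu$ positive and changes these values arbitrarily little on a given compact range of $\lambda$.

There is also a form of the theorem which holds at all densities and lowers the field by an arbitrarily small amount.

\begin{theo}\label{general}
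Let $\lambda>0$, $0<s<1$, and let $R\ge1$ be an integer. If every cover $\cG$ of $F$ satisfies
\[
\sum_{S\in\cG}\Big(\frac{1-s}{8R}\Big)^{|S|}\rho_{s\lambda}(S)>\frac12,
\]
then $\mu_\lambda(F)\ge1-\ell\,(3/4)^R$.
\end{theo}

The logarithm is the cost of completing a witness. Half of a witness appears after a bounded shift of the field, even if each witness is weighted in its own way.

\begin{theo}\label{selector}
For each $A\in F$, let $\nu_A$ be a probability measure on the set $A$. For every $\lambda>5\lambda_E$,
\[
\mu_\lambda\Big(\max_{A\in F}\nu_A(X)\ge\tfrac12\Big)\ge1-\frac{8}{\lambda/\lambda_E-5}.
\]
Consequently, let $\lambda>0$ and let $\Phi(X)=\sup_{h\in H}\sum_{x\in X}h_x$, where $H\subset[0,\infty)^V$ and $0<\EE_{\mu_\lambda}\Phi<\infty$. Then the event $\{\Phi\ge4\,\EE_{\mu_\lambda}\Phi\}$ has a cover $\cG$ with $\sum_{S\in\cG}\rho_{\lambda/25}(S)\le1/2$.
\end{theo}

For product measures, the second statement is Talagrand's conjecture on selector processes, proved in \cite{PP2}.

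\subsection{Proofs of Theorems \ref{main}, \ref{general} and \ref{selector}}\label{proofs}

Theorems \ref{main} and \ref{general} follow from the next proposition. Its proof runs the minimal fragment argument of \cite{PP1} along the process $(Y_t)$. The bookkeeping is close to that of \cite{PV,TV}, and the repetition of unsuccessful steps is due to Bell \cite{Bell}.

\begin{prop}\label{fragments}
Let $\lambda,\Delta>0$ and let $R\ge1$ be an integer with $R\Delta<1$. Let $c$ be a nonnegative function on the subsets of $V$ such that
\begin{equation}\label{cost}
8^{|T|}c(T)\le\Big(\frac\Delta u\Big)^{|T|}\rho_{u\lambda}(T)\qquad\text{for all }T\subset V\text{ and }u\in\{1-\Delta,\dots,1-R\Delta\}.
\end{equation}
If $\sum_{S\in\cG}c(S)>1/2$ for every cover $\cG$ of $F$, then $\mu_\lambda(F)\ge1-\ell\,(3/4)^R$.
\end{prop}

\begin{proof}
Write $c(\cG)=\sum_{S\in\cG}c(S)$. Let $r$ be the integer such that $2^{r-1}\le\ell\le2^r-1$, and put
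\[
\alpha_i=\sum_{m=2^{i-1}}^{2^i-1}\binom{2m-1}{m}8^{-m},\qquad i\ge1 .
\]
From $\sum_{m\ge0}\binom{2m}{m}z^m=(1-4z)^{-1/2}$ we get $2\sum_{i\ge1}\alpha_i=\sqrt2-1<1/2$.

For $j=0,\dots,R$, we construct an integer $i_j\in\{0,\dots,r\}$ and two families $\cH_j$ and $\cG_j$. They are functions of $Y_\Delta,\dots,Y_{j\Delta}$ and have the following properties:
\begin{itemize}
\item[(a)] each $A\in\cH_j$ satisfies $|A|\le2^{i_j}-1$ and $A\cup Y_{j\Delta}\in F$;
\item[(b)] $\cH_j\cup\cG_j$ covers $F$;
\item[(c)] $c(\cG_j)\le2\sum_{i>i_j}\alpha_i$.
\end{itemize}
Start with $i_0=r$, $\cG_0=\varnothing$, and $\cH_0$ equal to the family of minimal elements of $F$. If $i_{j-1}=0$, step $j$ changes nothing. Suppose that $i=i_{j-1}\ge1$. For $Z\subset V$, let $\cM(Z)$ be the family of inclusion-minimal members of $\{A\setminus Z:A\in\cH_{j-1}\}$. Let $\cM^+(Z)$ consist of the members of $\cM(Z)$ of size at least $2^{i-1}$. Take $Z=Y_{j\Delta}$, and call step $j$ \emph{successful} if $c(\cM^+(Z))\le2\alpha_i$. In that case set
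\[
i_j=i-1,\qquad\cH_j=\cM(Z)\setminus\cM^+(Z),\qquad\cG_j=\cG_{j-1}\cup\cM^+(Z).
\]
Otherwise set $i_j=i$, $\cH_j=\cM(Z)$ and $\cG_j=\cG_{j-1}$. Each member of $\cH_{j-1}$ contains a member of $\cM(Z)$, so (b) is preserved. Properties (a) and (c) are preserved by construction.

Let us show that step $j$ is successful with conditional probability at least $1/2$. Let $P$ be the conditional law of $Y_{j\Delta}$ given the previous steps. The members of $\cM(Z)$ are disjoint from $Z$, so \eqref{ratio} and \eqref{cost} give
\begin{equation}\label{switch}
\sum_ZP(Z)\,c(\cM^+(Z))\le\sum_Z\ \sum_{T\in\cM^+(Z)}8^{-|T|}P(Z\cup T).
\end{equation}
Group the pairs $(Z,T)$ according to $Z'=Z\cup T$. If $Z'$ arises in this way, it contains a member of $\cH_{j-1}$; fix one and call it $A'$. For any pair with union $Z'$, the set $A'\setminus Z$ is contained in $T$. By minimality it equals $T$, and so $T\subset A'$. Moreover $T$ determines $Z=Z'\setminus T$. Hence, for $2^{i-1}\le m\le 2^i-1$, the number of pairs with union $Z'$ and $|T|=m$ is at most
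\[
\binom{2^i-1}{m}\le\binom{2m-1}{m}.
\]
Since $\sum_{Z'}P(Z')=1$, the right-hand side of \eqref{switch} is at most $\alpha_i$. Markov's inequality proves the claim.

It follows that the expectation of $2^{i_j}\one\{i_j\ge1\}$ is multiplied by at most $3/4$ at each step. Therefore
\[
\PP(i_R\ge1)\le2^{r-1}(3/4)^R\le\ell\,(3/4)^R .
\]
Suppose finally that $i_R=0$. By (c) we have $c(\cG_R)<1/2$, so $\cG_R$ does not cover $F$. By (b), $\cH_R$ is nonempty. By (a), its only member is the empty set, and $Y_{R\Delta}\in F$. Since $Y_{R\Delta}\subset X$, we conclude that $X\in F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $\Delta=(1-s)/R$ and $c(T)=(\Delta/8)^{|T|}\rho_{s\lambda}(T)$. The values of $u$ in \eqref{cost} lie in $[s,1]$, so \eqref{cost} follows from the monotonicity of $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\lambda'>\lambda_E$. We prove the first inequality with $\lambda'$ in place of $\lambda_E$, and then let $\lambda'$ decrease to $\lambda_E$. If $\lambda<17\lambda'$ there is nothing to prove, since $2e^{-17/60}>1$. Otherwise put
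\[
R=\Big\lfloor\frac{\lambda/\lambda'-1}{16}\Big\rfloor\ge1,\qquad s=\frac1{1+16R},\qquad\Delta=\frac{1-s}R=16s .
\]
For $s\le u\le1$, Lemma \ref{growth} gives
\[
\Big(\frac\Delta u\Big)^{|T|}\rho_{u\lambda}(T)\ge\Big(\frac\Delta{2s}\Big)^{|T|}\rho_{s\lambda}(T)=8^{|T|}\rho_{s\lambda}(T).
\]
So \eqref{cost} holds for $c=\rho_{s\lambda}$. Since $s\lambda\ge\lambda'>\lambda_E$, every cover has $c(\cG)>1/2$. Proposition \ref{fragments} yields
\[
1-\mu_\lambda(F)\le\ell\,(3/4)^{(\lambda/\lambda'-17)/16}\le2\ell\exp\Big(-\frac\lambda{60\lambda'}\Big).
\]
The second inequality follows by taking $\lambda=\min(\lambda_c,\lambda_*)$, at which $\mu_\lambda(F)\le1/2$.
\end{proof}

For Theorem \ref{selector}, a single step of thinning suffices. The choice of fragments is the one of Bednorz, Martynek and Meller \cite{BMM}.

\begin{proof}[Proof of Theorem \ref{selector}]
Let $\lambda_E<\lambda'<\lambda/5$ and $L=\lambda/\lambda'-1>4$. Let $P$ be the law of $Y_\Delta$, where $\Delta=1-\lambda'/\lambda$. By \eqref{ratio},
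\begin{equation}\label{onestep}
P(Z)\,\rho_{\lambda'}(T)\le L^{-|T|}P(Z\cup T)\qquad\text{if }Z\cap T=\varnothing .
\end{equation}
Call $Z$ \emph{poor} if $\nu_A(Z)<1/2$ for all $A\in F$. If $X$ is poor, then so is $Y_\Delta$.

Let $Z$ be poor and $A\in F$. The piecewise linear function
\[
\varphi_{A,Z}(y)=\sum_{x\in Z}\min(\nu_A(x),y)-\frac12\sum_{x\in V}\min(\nu_A(x),y)
\]
vanishes at $0$ and is negative at $1$. Let $y(A,Z)$ be the largest $y\in[0,1]$ at which it is nonnegative, and let $A_Z=\{x\in A:\nu_A(x)>y(A,Z)\}$. The right derivative at $y(A,Z)$ is negative and equals $|A_Z\cap Z|-|A_Z|/2$. Thus
\begin{equation}\label{half}
|A_Z\setminus Z|>|A_Z|/2 .
\end{equation}
Among the sets $B\in F$ with $B_Z\setminus Z\subset A$, which include $A$, choose one that minimizes first $j=|B_Z|$ and then $m=|B_Z\setminus Z|$. Call $T=B_Z\setminus Z$ a \emph{fragment of $Z$ of type $(j,m)$}. By \eqref{half}, $1\le m\le j\le2m-1$. As $A$ ranges over $F$, the fragments of $Z$ form a cover $\cG(Z)$ of $F$.

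Fix $Z'$, $j$ and $m$. We claim that at most $\binom jm$ pairs $(Z,T)$ exist such that $Z$ is poor, $T$ is a fragment of $Z$ of type $(j,m)$, and $Z\cup T=Z'$. Fix one such pair $(Z_0,T_0)$, with $T_0=B_{Z_0}\setminus Z_0$ and $|B_{Z_0}|=j$. Let $(Z,T)$ be another, obtained from $A\in F$. Put $y_0=y(B,Z_0)$. We pass from $Z_0$ to $Z$ by adding $T_0$ and removing $T$, and $\nu_B(x)>y_0$ on $T_0$. Hence
\[
\varphi_{B,Z}(y_0)\ge\varphi_{B,Z_0}(y_0)+my_0-my_0\ge0 .
\]
So $B_Z\subset B_{Z_0}\subset Z'$, and $B_Z\setminus Z\subset T\subset A$. The set $B$ is therefore a competitor in the definition of $T$. Minimality of $j$ forces $B_Z=B_{Z_0}$, and then minimality of $m$ forces $T=B_Z\setminus Z$. Thus $T\subset B_{Z_0}$, which proves the claim.

Since $\lambda'>\lambda_E$, each $\cG(Z)$ has total correlation larger than $1/2$ at $\lambda'$. By \eqref{onestep} and the claim,
\[
\frac12\,\PP(Y_\Delta\text{ is poor})\le\sum_{Z\text{ poor}}P(Z)\sum_{T\in\cG(Z)}\rho_{\lambda'}(T)\le\sum_{m\ge1}L^{-m}\sum_{j=m}^{2m-1}\binom jm\le\sum_{m\ge1}\Big(\frac4L\Big)^m=\frac4{L-4}.
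\]
Letting $\lambda'$ decrease to $\lambda_E$ proves the first statement.

For the second, let $F=\{\Phi\ge4\EE_{\mu_\lambda}\Phi\}$, which we may assume nonempty. The set $H$ is bounded, so we may also assume it compact. For $A\in F$, let $\nu_A$ be proportional to the restriction to $A$ of a vector $h$ achieving $\Phi(A)$. If $\lambda\ge25\lambda_E(F)$, the first statement gives $\Phi\ge2\EE_{\mu_\lambda}\Phi$ with probability at least $3/5$, contradicting Markov's inequality. Hence $\lambda/25<\lambda_E(F)$, and the required cover exists.
\end{proof}

\section{Coarse thresholds and local configurations}\label{sec:coarse}

The appearance of a fixed local configuration typically has a coarse threshold: its probability moves from near $0$ to near $1$ while the field crosses an interval of length of order one \cite{Cou08}. We now prove a result in the converse direction. Say that $S\subset V$ is an \emph{$\varepsilon$-booster} of $F$ at $\lambda$ if
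\[
\mu_\lambda(F\mid S\subset X)\ge1-\varepsilon .
\]

\begin{theo}\label{booster}
There is an absolute constant $C$ with the following property. Let $\mu$ be ferromagnetic, $\lambda\le\lambda_*$, $K\ge1$ and $\alpha,\varepsilon\in(0,1)$. Let $F$ be an increasing event such that
\[
\mu_\lambda(F)\ge\alpha\qquad\text{and}\qquad\lambda\frac d{d\lambda}\mu_\lambda(F)\le K .
\]
Put $w=\lceil\exp(CK/(\alpha\varepsilon))\rceil$. Then, with $\mu_\lambda$-probability at least $\alpha^2(\varepsilon/12w)^{2w}$, the configuration $X$ contains an $\varepsilon$-booster of size at most $w$.
\end{theo}

For product measures, Bourgain \cite{Fri} showed that $X$ contains with positive probability a bounded set that raises the probability of $F$ by a constant. Hatami \cite{Hat} showed that some bounded set raises it to $1-\varepsilon$. Theorem \ref{booster} contains both conclusions. For the Ising model it yields a criterion valid at all fields.

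\begin{coro}\label{window}
Let $\alpha,\varepsilon,h\in(0,1)$. There exist $w$ and $\delta>0$, depending only on these three numbers, such that the following holds for the Ising model \eqref{ising} on any graph. Suppose that $F$ is increasing and that $\alpha\le\mu_{a,b}(F)\le1-\alpha$ for all $a$ in an interval of length $h$. Then, for some $a$ in this interval, one of the two following statements holds:
\begin{itemize}
\item with probability at least $\delta$, the configuration is positive on a set $S$ such that $|S|\le w$ and $\mu_{a,b}(F\mid S\text{ is positive})\ge1-\varepsilon$;
\item with probability at least $\delta$, the configuration is negative on a set $S$ such that $|S|\le w$ and $\mu_{a,b}(F\mid S\text{ is negative})\le\varepsilon$.
\end{itemize}
\end{coro}

Indeed, the derivative of $\mu_{a,b}(F)$ in $a$ is at most $1/h$ at some point of the interval. If $a\le0$ there, apply Theorem \ref{booster} to $F$. Otherwise apply it to $F^\dagger$ at field $-a$. Thus a property that no bounded configuration can nearly decide has a threshold window of vanishing length, uniformly in the graph and the temperature.

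We use the following solution of Friedgut's conjecture. It was proved by Liu and Meng \cite{LM}, and the bound stated here is that of Filmus and Minzer \cite[Theorem 1.4]{FM}. We identify a vector of bits with its set of ones.

\begin{theo}[\cite{LM,FM}]\label{dnf}
Let $\omega$ be a finite vector of independent Bernoulli bits of parameter $p\le1/2$, and let $g(\omega)\in\{0,1\}$ be increasing. Suppose that the sum over all bits of the probability that resampling this bit changes $g$ is at most $I$, where $I\ge1$. Then for each $0<\eta<1$ there is a family $\mathcal T$ of sets of bits, each of size at most $2^{O(I/\eta)}$, such that
\[
\PP\big(g(\omega)\ne\one\{\tau\subset\omega\text{ for some }\tau\in\mathcal T\}\big)\le\eta .
\]
\end{theo}

We encode $X$ by independent bits, revealing the vertices one at a time as in \cite{GG}. The difficulty is that a set of bits given by Theorem \ref{dnf} need not correspond to positive vertices of $X$.

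\begin{proof}[Proof of Theorem \ref{booster}]
Write $\mu$ for $\mu_\lambda$, label $V=\{1,\dots,n\}$, and put $X_{<i}=X\cap\{1,\dots,i-1\}$. For $\xi\subset\{1,\dots,i-1\}$, define
\[
\pi_i(\xi)=\mu(i\in X\mid X_{<i}=\xi),
\]
\[
f_i^+(\xi)=\mu(F\mid X_{<i}=\xi,\ i\in X),\qquad f_i^-(\xi)=\mu(F\mid X_{<i}=\xi,\ i\notin X).
\]
By Property \ref{mono}, these functions are increasing in $\xi$, and $f_i^+\ge f_i^-$.

\emph{Step 1: a bound on influences.} By Property \ref{mono},
\[
\mu(F\mid i\notin X)=\EE[f_i^-(X_{<i})\mid i\notin X]\le\EE[f_i^-(X_{<i})\mid i\in X].
\]
Since $\rho_\lambda(i)\le1/2$, it follows that
\begin{align*}
\Cov(\one_F,\one\{i\in X\})&=\rho_\lambda(i)(1-\rho_\lambda(i))\big(\mu(F\mid i\in X)-\mu(F\mid i\notin X)\big)\\
&\ge\tfrac12\,\EE\big[\pi_i\,(f_i^+-f_i^-)(X_{<i})\big].
\end{align*}
Summing over $i$ and using \eqref{russo}, we obtain
\begin{equation}\label{influence}
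\sum_i\EE\big[\pi_i\,(f_i^+-f_i^-)(X_{<i})\big]\le2K .
\end{equation}

\emph{Step 2: the encoding.} Let $p>0$ be small; it will tend to $0$ with $\mu$ and $F$ fixed. Let $h_i(\xi)$ be the least integer $h$ such that $1-(1-p)^h\ge\pi_i(\xi)$. It is increasing in $\xi$, and $1-(1-p)^{h_i(\xi)}$ is within $p$ of $\pi_i(\xi)$. Give each vertex $i$ a row of $\max_\xi h_i(\xi)$ independent Bernoulli bits of parameter $p$, and let $\omega$ be the collection of all these bits.

Define $X(\omega)$ recursively: $i\in X(\omega)$ if one of the first $h_i(X_{<i}(\omega))$ bits of row $i$ equals one. For $S\subset V$, define $X^S(\omega)$ by the same recursion, except that the vertices of $S$ are declared positive. These sets are increasing in $\omega$. The law of $X(\omega)$ is within $np$ of $\mu$ in total variation. Moreover,
\begin{equation}\label{force}
\PP(X^S(\omega)\in F)\le\mu(F\mid S\subset X)+np .
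\end{equation}
To see this, replace the conditional probabilities in the recursion with the exact values $\pi_i$, at a cost of at most $np$. Under $\mu(\cdot\mid S\subset X)$, the conditional probability that $i$ is positive given $X_{<i}$ is at least $\pi_i(X_{<i})$, and it equals $1$ if $i\in S$. As $\pi_i$ is increasing, the two sets can be coupled vertex by vertex so that the first is contained in the second.

Let $g(\omega)=\one\{X(\omega)\in F\}$. The sum of the resampling probabilities in Theorem \ref{dnf} is at most twice the expected number of ones whose removal changes $g$. Row $i$ contains at most one such bit. It contains one only if $i\in X(\omega)$ and declaring $i$ negative, then continuing the recursion, changes $g$. Given the previous rows, the probability of this last event tends to $\pi_i(f_i^+-f_i^-)(X_{<i})$ as $p\to0$. By \eqref{influence}, Theorem \ref{dnf} applies with $I=5K$ for small $p$. Take $\eta=\alpha\varepsilon/16$. For a suitable $C$, we obtain a family $\mathcal T$ of sets of at most $w$ bits.

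\emph{Step 3: good sets of bits.} Order $\mathcal T$. For $\tau\in\mathcal T$, let $R_\tau$ be the event that $\omega\cup\tau$ contains no earlier member of $\mathcal T$. It is decreasing and does not depend on the bits of $\tau$. The events $E_\tau=\{\tau\subset\omega\}\cap R_\tau$ are disjoint, and their union is the event that $\omega$ contains a member of $\mathcal T$. Put
\[
q_\tau=\PP(E_\tau)=p^{|\tau|}\PP(R_\tau),\qquad e_\tau=\PP\big(g(\omega\cup\tau)=0\big).
\]
By Harris' inequality, $\PP(E_\tau\cap\{g=0\})\ge q_\tau e_\tau$. Hence $\sum_\tau q_\tau e_\tau\le\eta$, while $\sum_\tau q_\tau\ge\alpha-np-\eta$. Call $\tau$ \emph{good} if $e_\tau\le\varepsilon/4$. For small $p$,
\begin{equation}\label{good}
\sum_{\tau\text{ good}}q_\tau\ge\alpha-np-\eta-\frac{4\eta}\varepsilon\ge\frac\alpha2 .
\end{equation}

\emph{Step 4: from bits to vertices.} Let $\tau$ be good, and let $T_\tau$ be the set of vertices whose row meets $\tau$. Define
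\[
S_\tau=\Big\{i\in T_\tau:\ \PP\big(i\in X(\omega\cup\tau)\big)\ge\frac\varepsilon{4w}\Big\}.
\]
Outside an event of probability at most $\varepsilon/4$, the set $X(\omega\cup\tau)$ avoids $T_\tau\setminus S_\tau$. When it does, induction on $i$ shows that $X(\omega\cup\tau)\subset X^{S_\tau}(\omega)$, because the rows outside $T_\tau$ are the same in $\omega$ and in $\omega\cup\tau$. So $\PP(X^{S_\tau}(\omega)\in F)\ge1-\varepsilon/2$. By \eqref{force}, $S_\tau$ is an $\varepsilon$-booster as soon as $np\le\varepsilon/2$. It has at most $w$ vertices, and Harris' inequality gives
\begin{equation}\label{present}
\PP\big(S_\tau\subset X(\omega\cup\tau)\big)\ge(\varepsilon/4w)^w .
\end{equation}

\emph{Step 5: a second moment.} Let $B$ be the event that $X(\omega)$ contains an $\varepsilon$-booster of size at most $w$, and let
\[
\varphi=\sum_{\tau\text{ good}}\PP(R_\tau)\,\one\{\tau\subset\omega\}.
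\]
By \eqref{good} and \eqref{present},
\[
\EE[\varphi\one_B]\ge\sum_{\tau\text{ good}}q_\tau\,\PP\big(S_\tau\subset X(\omega\cup\tau)\big)\ge\frac\alpha2\Big(\frac\varepsilon{4w}\Big)^w .
\]
For any set $J$ of bits, the disjointness of the events $E_{\tau'}$ gives
\[
\sum_{\tau'\supset J}p^{|\tau'\setminus J|}\,\PP(R_{\tau'})=\sum_{\tau'\supset J}\PP(E_{\tau'}\mid J\subset\omega)\le1 .
\]
Grouping the sets $\tau'$ according to $J=\tau\cap\tau'$, we get
\[
\EE\varphi^2\le\sum_\tau q_\tau\sum_{\tau'}p^{|\tau'\setminus\tau|}\,\PP(R_{\tau'})\le2^w .
\]
By the Cauchy--Schwarz inequality,
\[
\PP(B)\ge2^{-w}\,\frac{\alpha^2}4\Big(\frac\varepsilon{4w}\Big)^{2w}\ge\alpha^2\Big(\frac\varepsilon{12w}\Big)^{2w}.
\]
The family of boosters does not depend on $p$. Letting $p\to0$ ends the proof.
\end{proof}

For product measures, Theorem \ref{dnf} says more than Theorem \ref{booster}: the event $F$ is itself close to the event that some member of a family of bounded sets occurs. We have not proved this stronger statement for ferromagnets, and we leave it as an open question.

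\end{document}
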